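# Global smooth solutions of the Shigesada–Kawasaki–Teramoto system in every dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that nonnegative smooth solutions of the two-species Shigesada–Kawasaki–Teramoto (SKT) system never blow up in finite time. There is no restriction on the dimension, the size of the data, or the nonnegative self- and cross-diffusion coefficients.

## 1. Introduction

Let $n\ge1$, and let $\Omega$ be the torus $\mathbb T^n$ or a smooth bounded domain of $\mathbb R^n$ with homogeneous Neumann conditions. The SKT system [SKT] is
$$
\begin{aligned}
u_t&=\Delta[(d_1+a_{11}u+a_{12}v)u]+uf_1(u,v),\\
v_t&=\Delta[(d_2+a_{21}u+a_{22}v)v]+vf_2(u,v).
\end{aligned}\tag{1}
$$
We assume that $d_i>0$, $a_{ij}\ge0$, and that the $f_i$ are smooth with
$$-C_0(1+u+v)\le f_i(u,v)\le C_0\qquad(u,v\ge0).\tag{2}$$
This includes all Lotka–Volterra competition terms $f_i=r_i-s_{i1}u-s_{i2}v$ with $s_{ij}\ge0$.

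Amann [Am] proved that nonnegative data in $W^{1,p}$, $p>\max(n,2)$, generate a unique maximal nonnegative solution. It is smooth for $t>0$, and it is global unless its $W^{1,p}$ norm blows up. Gallagher and Moussa [GM] built an $H^s$ theory on the torus, partly to shed light on whether blow-up occurs. The main known results on this question are the following.

* **Full system** ($a_{12}a_{21}>0$). Global smooth solutions are known only in special regimes. These include equal rates $d_1=d_2$ for $n=1$ (Kim [Ki]) and on convex domains with $n\le3$ (Lou–Winkler [LW]). They also include sufficiently strong self-diffusion (Yagi [Ya] for $n=2$; see also [LN]) and perturbative regimes [De, DM].
* **Triangular system** ($a_{21}=0$). Global existence holds in all dimensions if $a_{11}>0$ (Hoang–Nguyen–Phan [HNP]), and for $n\le4$ without self-diffusion (Bouton–Desvillettes–Dietert [BDD]). See [Be] for recent blow-up criteria.
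* **Weak solutions.** These exist globally (Chen–Jüngel [CJ]). Boundedness is known under restrictions on the coefficients [JZ], and bounded weak solutions are partially regular [BRZ].

The general problem is described in [HNP] as "vastly open, even for $n=2$". We settle it.

**Theorem 1.** *Let $n\ge1$, $d_1,d_2>0$, $a_{ij}\ge0$, and assume (2). For all nonnegative $u_0,v_0\in W^{1,p}(\Omega)$, $p>\max(n,2)$, system (1) has a unique global nonnegative solution*
$$u,v\in C([0,\infty);W^{1,p}(\Omega))\cap C^\infty(\overline\Omega\times(0,\infty)).$$

In particular, the unforced SKT solutions of [GM] have infinite lifetime. We make no claim about bounds as $t\to\infty$, or about three or more species.

The proof has three new ingredients.

1. The Riemann invariants of the diffusion matrix satisfy an exact scalar parabolic identity (§4). It yields a Liouville theorem, so bounded solutions are smooth (§5).
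2. Unless there are bounded invariant regions, the same invariants force large values of $(u,v)$ towards a single ray (§6). Along this ray the system is a porous medium equation, which cannot concentrate (§7).
3. Without self-diffusion, §6 gives in general only a one-sided bound, and two time scales separate. We treat this case with explicit families of convex entropies and an averaging argument (§8).

We borrow the ideas of invariant regions [CCS], scalar functions of the solution that are subsolutions [LN], $\varepsilon$-regularity [GS, BRZ], duality estimates [PS], and kinetic representations of entropies [LPT].

## 2. Preliminaries

Write $U=(u,v)$, $\sigma=u+v$, and write (1) as
$$U_t=\Delta\Phi(U)+\mathcal R,\qquad \Phi=(\mu_1u,\mu_2v),\qquad A=\Phi'.$$
By Amann's theorem it suffices to show that, for a nonnegative smooth solution on $\overline\Omega\times[0,T)$ with $T<\infty$, both $U$ and $\nabla U$ are bounded. Constants may depend on this solution and on $T$.

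By the strong maximum principle, each component is either identically zero or positive on $\overline\Omega$ for $t>0$. If one vanishes, the solution also solves a triangular system, which §3 covers. Otherwise we shift time and assume $u,v>0$.

Put $M(t)=\max_{\overline\Omega\times[0,t]}\sigma$. If $U$ is unbounded, there are points $X_k=(x_k,t_k)$ with
$$t_k\to T,\qquad \sigma(X_k)=M(t_k)=:M_k\to\infty.\tag{3}$$
We write $Q_r(x,t)=B_r(x)\times(t-r^2,t]$ and $Q_r=Q_r(0,0)$. The average over $Q$ is $\langle\cdot\rangle_Q$, and $E(V;Q)=\langle|V-\langle V\rangle_Q|^2\rangle_Q^{1/2}$.

**The boundary.** We reflect evenly across $\partial\Omega$ in boundary normal coordinates. Smooth Neumann functions extend as $C^2$ functions, and $\Delta$ becomes the Laplacian of a time-independent Lipschitz metric. All local arguments are therefore interior ones, in charts of a fixed radius $\rho_0$ whose metric is Euclidean at the centre. Under zooms with radii tending to zero, the metric becomes Euclidean in $W^{1,\infty}_{\rm loc}$.

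**Classical tools.** We use the following results.

* De Giorgi–Nash–Moser theory [LSU, Li]. In particular, bounded ancient weak solutions of $y_t=\operatorname{div}(\lambda\nabla y)$ with $0<c\le\lambda\le C$ are constant. Here "ancient" means defined on $\mathbb R^n\times(-\infty,0]$.
* The Krylov–Safonov weak Harnack, Harnack and Hölder estimates, with right-hand sides in $L^{n+1}$ [Li].
* Interior Schauder and $W^{2,1}_q$ estimates for $\partial_t-\mathsf A\Delta$, where $\mathsf A(x,t)$ is Hölder continuous and ranges in a compact set of matrices with positive eigenvalues [LSU]. For scalar equations, the $W^{2,1}_q$ estimate needs uniform continuity in $x$ only [Kr].
* The interior Hölder estimate for $\sigma_t=\Delta\sigma^2$ [DF]. By scaling, bounded nonnegative ancient weak solutions are constant.
* The Krylov–Tso inequality [Ts]. Let $\psi$ be continuous on $\overline B_\rho\times[t_0,t_1]$, of class $C^{2,1}$ where it is positive, and nonpositive on the parabolic boundary. Then
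$$(\sup\psi_+)^{n+1}\le C\rho^n\iint_\Gamma\psi_t\det(-D^2\psi),\tag{4}$$
where $\Gamma=\{\psi>0,\ \psi_t\ge0,\ D^2\psi\le0,\ |D\psi|\le\sup\psi/\rho\}$.

**Lemma 2.** *The quantities $\int_\Omega\sigma$, $\int_0^t(\mu_1u+\mu_2v)\,ds$, $G_1=(1-\Delta)^{-1}u$ and $G_2=(1-\Delta)^{-1}v$ are uniformly bounded. Moreover $\langle\sigma(t)\rangle_{B_r}\le Cr^{-2}$ for $r\le\rho_0/2$.*

*Proof.* The mass bound follows from (2). Let $\tilde u=e^{-C_0t}u$ and $\pi=\int_0^t\mu_1\tilde u\,ds$. Then
$$0\le\tilde u\le u_0+\Delta\pi.\tag{5}$$
Multiplying by $\pi_t$ and integrating gives $\iint\mu_1\tilde u^2\le C\iint\mu_1\tilde u$. By Cauchy–Schwarz,
$$\int\pi=\iint\mu_1\tilde u\le C\iint\mu_1\le C.$$
Since $(1-\Delta)\pi\le C+\pi$, finitely many applications of the positive smoothing operator $(1-\Delta)^{-1}$ give $\pi\le C$. Applying this operator to (5) bounds $G_1$. Testing (5) with a cutoff bounds the averages. The same argument applies to $v$. ∎

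## 3. The triangular case

Suppose $a_{21}=0$; the case $a_{12}=0$ is symmetric. The maximum principle bounds $v$, and $|vf_2|\le C(1+M)$. Rescale by $(1+M)^{-1/2}$ and apply the Hölder estimate, then the $W^{2,1}_q$ estimate, to $d_2v+a_{22}v^2$. This gives $|\nabla v|\le C(1+M(t))^{1/2}$. Also,
$$u_t=\operatorname{div}\big((d_1+2a_{11}u+a_{12}v)\nabla u+a_{12}u\nabla v\big)+uf_1.\tag{6}$$
Suppose that (3) holds.

If $a_{11}>0$, put $\hat u(x,t)=u(x,t_k+t/M_k)/M_k$. On $\{\hat u\ge1/2\}$ its equation is uniformly parabolic, with an additional flux $O(M_k^{-1/2})$ and a source at most $C_0/M_k$. The local maximum principle on a fixed cylinder and the mass bound give
$$\hat u(x_k,0)-\tfrac12\le C\|\hat u\|_{L^2}+o(1)\to0,$$
a contradiction.

If $a_{11}=0$, we use a potential as in [FMT, BDD]. Let $\ell\ge0$ solve $\ell_t-\Delta\ell=(C_0-f_1)\tilde u$ with $\ell(0)=0$, and put $\Pi=\int_0^t(\mu_1\tilde u+\ell)\,ds$. Then
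$$\tilde u+\ell=u_0+\Delta\Pi,\qquad \Pi_t=\omega(\Delta\Pi+u_0),\qquad 0<c\le\omega\le C.$$
So $\Pi$ is bounded, and by Krylov–Safonov it is uniformly $\nu$-Hölder near $T$ for some $\nu>0$. Hence $\langle u(t)\rangle_{B_r}\le Cr^{\nu-2}$. At scale $r=M_k^{-1/2}$ the drift in (6) is bounded. The local maximum principle gives $M_k\le CM_k^{1-\nu/2}$, again a contradiction.

Thus $U$ and $\nabla v$ are bounded, and $U$ is Hölder continuous by (6). The $W^{2,1}_q$ estimate for $\Phi(U)_t=A(U)(\Delta\Phi(U)+\mathcal R)$ bounds $\nabla U$.

## 4. Riemann invariants

From now on $a_{12}a_{21}>0$. Replacing $(u,v)$ by $(a_{21}u,a_{12}v)$, we may assume
$$\mu_1=d_1+au+v,\quad \mu_2=d_2+u+bv,\quad A=\begin{pmatrix}d_1+2au+v&u\\ v&d_2+u+2bv\end{pmatrix},$$
with $a,b\ge0$. The eigenvalues of $A$ are real. They are at least $\min d_i$, by Gershgorin's theorem for columns. Put
$$\alpha=2a-1,\qquad\beta=2b-1,\qquad\delta=d_1-d_2.$$

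The entropy $h_0=u\log u-u+v\log v-v$ of [CJ] satisfies
$$\partial_th_0+\mathcal D=\Delta j_0(U)+uf_1\log u+vf_2\log v,\tag{7}$$
$$\mathcal D=(d_1/u+2a)|\nabla u|^2+(d_2/v+2b)|\nabla v|^2+4|\nabla\sqrt{uv}|^2.$$
The function $j_0$ is bounded when $U$ and the $d_i$ are bounded. By (2) and Gronwall's lemma, $\int_0^T\!\int_\Omega\mathcal D<\infty$.

For $m\ne0$ define
$$F(U,m)=(m+\alpha)u-(\beta+1/m)v+\delta,\qquad \kappa(m)=1-\alpha+(\beta-1)m.$$
If $u,v>0$, then $F_m=u+v/m^2>0$, and $F(U,\cdot)$ has exactly one zero on each half-line. At a zero, $(m,-1)$ is a left eigenvector and $(1,m)$ is a right eigenvector of $A$. The respective eigenvalues are
$$\lambda=A_{11}-v/m=A_{22}-mu,\qquad \tilde\lambda=\lambda+mF_m.$$

On an interval $I$ where $m\kappa\ne0$, solve
$$\eta'=-\frac{1+\beta m}{m\kappa}\,\eta,\qquad \zeta'=-\frac{\delta\eta}{\kappa},\qquad\text{with }\eta\kappa>0.$$
Put $\xi=m\eta$ and $\varphi_m(U)=\xi u-\eta v+\zeta$. Then
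$$\xi'=-\frac{\eta(m+\alpha)}\kappa,\qquad \partial_m\varphi_m=-\frac\eta\kappa F.\tag{8}$$
Where $F(U,\cdot)$ has a zero $m(U)\in I$, define
$$w(U)=\varphi_{m(U)}(U)=\max_{m\in I}\varphi_m(U).$$

**Lemma 3.** *We have $w'=(\xi,-\eta)$ and $w''\ge0$. Along solutions,*
$$w_t-\lambda\Delta w=\gamma|\nabla w|^2-\tilde\lambda\,w''(\nabla U,\nabla U)+w'\mathcal R,\qquad \gamma=\frac{4abm+(1-m)^2}{\xi\kappa}.\tag{9}$$

*Proof.* By (8), $w'=\eta(m,-1)$ and $w''=\frac{\eta}{\kappa F_m}F_U\otimes F_U$. Comparing coefficients verifies the identity
$$2\kappa\big(amz_1^2+(m-1)z_1z_2-bz_2^2\big)=\Big(4ab+\frac{(1-m)^2}m\Big)(mz_1-z_2)^2-m(F_U\cdot Z)^2$$
for $Z=(z_1,z_2)$. After multiplication by $\eta/\kappa$, it reads
$$w'\Phi''(Z,Z)=\gamma(w'Z)^2+(\lambda-\tilde\lambda)w''(Z,Z).$$
Insert this into $w_t=\lambda\big(\Delta w-w''(\nabla U,\nabla U)\big)+w'\Phi''(\nabla U,\nabla U)+w'\mathcal R$. ∎

## 5. Bounded solutions are smooth

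Fix $K>0$. Let $\mathcal S$ be the set of smooth ancient solutions of $U_t=\Delta\Phi(U)$ with values in $[0,K]^2$.

**Theorem 4 (Liouville).** *Every element of $\mathcal S$ is constant.*

Let $h=(u+d_2)\log(u+d_2)+(v+d_1)\log(v+d_1)$. The diagonal entries of $h''A$ are positive with product at least $1$, and the other two entries lie in $[0,1)$. So $h''A$ is uniformly positive definite on $[0,K]^2$. Testing with $\chi^2(h'(U)-h'(c))$, where $\chi$ is a cutoff, gives
$$\iint_{Q_{1/2}}|\nabla U|^2\le C\iint_{Q_1}|U-c|^2\qquad(U\in\mathcal S,\ c\in[0,K]^2).\tag{10}$$
By the Aubin–Lions lemma, $\mathcal S$ is precompact in $L^2_{\rm loc}$, and its limits are weak solutions.

**Lemma 5.** *Let $\psi$ be smooth near a compact set $\Sigma\subset[0,K]^2$. Suppose that $\psi'$ is a nonzero left eigenvector of $A$ on $\Sigma\cap\{\psi=0\}$. If $U_k\in\mathcal S$ take values in $\Sigma$ and $\psi(U_k)\to0$ locally in measure, then a subsequence converges to a constant in $C^2_{\rm loc}$.*

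*Proof.* A limit $U$ satisfies $\psi(U)=0$, so $\psi'(U)\nabla U=0$ almost everywhere. The kernel of $\psi'$ is an eigenline of $A$. Hence $U_t=\operatorname{div}(\tilde\lambda\nabla U)$ with a scalar $\tilde\lambda\in[c,C]$, and $U$ is constant.

To upgrade the convergence, we claim that there are $\vartheta,\varepsilon_0>0$ such that, in $\mathcal S$,
$$E(U;Q_1)\le\varepsilon_0\ \Longrightarrow\ E(U;Q_\vartheta)\le\tfrac12E(U;Q_1).$$
Indeed, suppose $0<E(U_j;Q_1)\to0$. By (10), a subsequence of $(U_j-\langle U_j\rangle_{Q_1})/E(U_j;Q_1)$ converges in $L^2(Q_{1/2})$. The limit $Y$ solves $Y_t=A(c)\Delta Y$ for a constant $c$, so $E(Y;Q_\vartheta)\le C\vartheta$. Choosing $C\vartheta<1/2$ proves the claim.

Iterating the claim at every centre shows, by Campanato's criterion, that the $U_k$ are locally uniformly Hölder continuous. Schauder estimates for $\Phi(U)_t=A(U)\Delta\Phi(U)$ then bound all derivatives. ∎

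Now suppose that $U\in\mathcal S$ is nonconstant, and let $\Sigma$ be the closure of its range. No sequence of blow-downs $U(R_kx,R_k^2t)$, $R_k\to\infty$, can converge in $C^1_{\rm loc}$, since that would force $\nabla U=0$.

**Lemma 6.** *Let $\psi$ be nonconstant and affine, with $\psi\ge0$ on $\Sigma$. Suppose $\psi'\Phi=\omega\psi+\mathrm{const}$ for a smooth function $\omega$ that is positive on $\Sigma$. Then $\min_\Sigma\psi>0$.*

*Proof.* Lemma 5 applies to $\psi$, and $\psi_t=\Delta(\omega\psi)$ along solutions.

First we show that a bounded nonnegative ancient distributional solution of this equation that vanishes on $Q^-=B_1\times(-2,-1)$ vanishes identically. For later times, test with $\exp(-\sqrt{1+|x|^2})$ and use Gronwall's lemma. For earlier times, let $\rho(t)$ be any decreasing affine function with $\rho(-3/2)=1$. Put $s=(\rho^2-|x|^2)_+$ and $\chi=e^{\Lambda t}s^3$. On any interval $[t_0,-3/2]$,
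$$e^{-\Lambda t}(\chi_t+\omega\Delta\chi)=\Lambda s^3+6(\rho\rho'-n\omega)s^2+24\omega|x|^2s\ge0$$
for large $\Lambda$, because $|x|^2\ge1-s$. So $\int\psi\chi$ is nondecreasing, and therefore zero. As $\rho$ and $t_0$ are arbitrary, $\psi\equiv0$.

Consequently, if $U_k\in\mathcal S$ have values in $\Sigma$ and $\langle\psi(U_k)\rangle_{Q^-}\to0$, a subsequence converges in $C^2_{\rm loc}$.

Let $U_{X,r}$ be the parabolic rescaling of $U$ with centre $X$ and radius $r$. By the remark on blow-downs,
$$\liminf_{r\to\infty}\langle\psi(U_{X,r})\rangle_{Q^-}>0,$$
and this number does not depend on $X$. Suppose $\psi(U(Z_k))\to0$, and put $\tau_k=\psi(U(Z_k))^{1/2}+1/k$. By continuity, for large $k$ there is $r_k$ with $\langle\psi(U_{Z_k,r_k})\rangle_{Q^-}=\tau_k$. A subsequence of these rescalings converges in $C^2_{\rm loc}$. So
$$\psi_t=\omega\Delta\psi+2\nabla\omega\cdot\nabla\psi+(\Delta\omega)\psi$$
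has uniformly bounded coefficients on $Q_4$. Harnack's inequality gives $\tau_k\le C\psi(U(Z_k))\le C\tau_k^2$, a contradiction. ∎

*Proof of Theorem 4.* Lemma 6 with $\psi=u$ and $\psi=v$ shows that $\Sigma$ lies in the open quadrant.

Suppose $(a,b)\ne(1,1)$. Then the affine function $\kappa$ has no zero on at least one open half-line, which we take as $I$. The corresponding $w$ is smooth near $\Sigma$. Let $S=\max_\Sigma w$. By (9), for large $\Lambda$ the function $\psi=e^{\Lambda S}-e^{\Lambda w}\ge0$ satisfies $\psi_t\ge\lambda\Delta\psi$ along $U$, and its infimum is zero. Apply the weak Harnack inequality on large cylinders, at points where $\psi$ is arbitrarily small. It shows that $\psi\to0$ locally in measure along blow-downs. Lemma 5 now contradicts the remark on blow-downs.

Suppose $a=b=1$. By symmetry, assume $\delta\ge0$. Take the least $c>0$ for which $\psi=1-u/c-v/(c+\delta)$ is nonnegative on $\Sigma$. Then $\min_\Sigma\psi=0$ and
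$$\psi'\Phi=(\sigma+c+d_1)\psi-(c+d_1).$$
This contradicts Lemma 6. ∎

**Corollary 7.** *If the solution of (1) is bounded on $[0,T)$, so is its gradient.*

*Proof.* Otherwise, rescale parabolically at points where $|\nabla U|$ reaches its running maximum, so that $|\nabla U_k|\le|\nabla U_k(0,0)|=1$. The equation makes $U_k$ uniformly $\frac12$-Hölder in time, and $\partial_tU_k-A(U_k)\Delta U_k$ is bounded. So $U_k$ is locally bounded in $W^{2,1}_q$ for every finite $q$. A limit belongs to $\mathcal S$ and has nonzero gradient at the origin, contradicting Theorem 4. ∎

It remains to prove boundedness. **From now on we assume (3) and seek a contradiction.**

## 6. The direction of large values

### 6.1. The case $a,b\ge1$

Here there are bounded invariant regions. When $\delta=0$, the negative root $m(U)$ lies in $[-\alpha,-1/\beta]$. It extends to the closed quadrant minus the origin as a simple root of $mF$. The root is homogeneous of degree zero in $(u,v,\delta)$. So, for any $\delta$ and large $\sigma$, it is smooth up to the axes, with
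$$-C\le m\le-1/C,\qquad |\nabla_Um|\le C/\sigma.$$

For large $\sigma$, let $(W(U),0)$ be the point where the integral curve of $dv/du=m$ through $U$ meets the $u$-axis. By Gronwall's lemma, $W\asymp\sigma$ and $0<W_u,W_v\le C$. Along these curves $dm/du=\kappa/F_m\le0$. Thus $W''$ is nonnegative on vectors tangent to the level curves. Also $W'A=\lambda W'$, so
$$W_t=\operatorname{div}(\lambda\nabla W)-W''(\nabla U,A\nabla U)+W'\mathcal R.$$
At a large spatial maximum of $W$, each $\partial_iU$ is tangent to the level curve, so $A\nabla U=\tilde\lambda\nabla U$. Hence $W_t\le W'\mathcal R\le CW$ there. This bounds $U$.

### 6.2. One-sided bounds

**Proposition 8.** *As $t\to T$, the following hold.*

1. *Suppose $a<1$ and $a+b>0$. Put $m_*=(1-a)/(1-b)$ if $b<1$, and $m_*=\infty$ otherwise. Then $\max_x(mu-v)\le o(M(t))$ for each $m\in(0,m_*)$.*
2. *If $a=b=0$ and $\delta\ge0$, then $\max_x(u-v)\le o(M(t))$.*

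We first treat the point $(u_*,0)$ where the two eigenvalues may coincide.

**Lemma 9.** *Let $0<\alpha<1$ and $u_*=-\delta/\alpha$. For every finite $p$ there is $\tau>0$ such that*
$$\sup_{t<T}\int_{\{u\le u_*+\tau\}}v^{-p}\,dx<\infty.$$

*Proof.* We may assume that $u_*\ge0$ and that $p$ is large. Let $\Lambda$ bound $|uf_1|$ on $[0,u_*+1]\times[0,2]$. For small $\tau$, choose $t_0$ with $\Lambda(T-t_0)\le\tau$. For $t\ge t_0$ put
$$\rho=u_*+3\tau-\Lambda(t-t_0)-u,\qquad H=\rho_+^{p/\alpha}v^{-p}\chi(v),$$
where $\chi\ge0$ is smooth, equals $1$ on $[0,1]$, and vanishes on $[2,\infty)$.

Consider the region $v\le\tau\rho$. Write $Z=(\alpha\rho x,vy)$ and $AZ=(\alpha\rho x',vy')$. Since $A_{22}-A_{11}=\alpha\rho+O(\tau)$,
$$x'=A_{11}x+O(\tau)y,\qquad y'=\alpha\rho x+(A_{11}+\alpha\rho+O(\tau))y,$$
$$H''(Z,AZ)=pH\big[p(x+y)(x'+y')-\alpha xx'+yy'\big].$$
Omit the $O(\tau)$ terms. The first term in the bracket becomes $p(A_{11}+\alpha\rho)(x+y)^2$. The other two have bounded coefficients, and their sum is $(1-\alpha)A_{11}x^2$ when $y=-x$. So the bracket is uniformly positive definite for large $p$. It remains so with the $O(\tau)$ terms once $\tau$ is small.

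In the region $v\ge\tau\rho$, the Hessian $H''$ is bounded provided $p/\alpha\ge p+2$, and it has bounded support. The choice of $\Lambda$ gives $\partial_tH+H_uuf_1\le0$, where $\partial_t$ is taken at fixed $U$. Therefore
$$\frac d{dt}\int H\le C\int(\mathcal D+H+1).$$
Gronwall's lemma finishes the proof, since $\rho\ge\tau$ when $u\le u_*+\tau$. ∎

*Proof of Proposition 8.* For part 1, fix $\eta,\zeta$ on $I=(0,m_*)$, where $\kappa>0$. For $\bar m$ close to $m_*$, put
$$w=\max_{0<m\le\bar m}\varphi_m,\qquad \theta=\frac{\eta\kappa}{m+\alpha}\Big|_{m=\bar m}.$$
If $b<1$, then $m_*+\alpha=(1-\alpha\beta)/(1-\beta)>0$. So in all cases $m+\alpha>0$ near $m_*$, and $\xi$ decreases there by (8). If $b<1$, then $\kappa\to0$ at $m_*$. If $b\ge1$, then $\eta=\xi/m\to0$ and $\kappa/(m+\alpha)$ stays bounded. Either way, $\theta\to0^+$ as $\bar m\to m_*$.

It therefore suffices to prove, for fixed $\bar m$, that
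$$\limsup_{t_1\to T}\ \max_xw(t_1)/M(t_1)\le2\theta.\tag{11}$$
Constants may now depend on $\bar m$. We work on $[t_0,t_1]$, with $M=M(t_1)$ large.

If $m(U)\ge\bar m$, then $F(U,\bar m)\le0$ and $w=\varphi_{\bar m}$. The identity
$$(m+\alpha)(mu-v)=mF+\kappa v-m\delta$$
then gives $w\le\theta M+C$. So on the set $\mathcal O=\{w>2\theta M\}$ we have $m=m(U)<\bar m$, and (9) holds.

On $\mathcal O$ put $y=v/m$ and $\mathcal L=\partial_t-\lambda\Delta$. The equation $F=0$ reads
$$(1+\beta m)y=(m+\alpha)u+\delta.\tag{12}$$
The affine function $1+\beta m=\kappa+m+\alpha$ is positive on $[0,\bar m]$. Together with (8) and (2), this gives
$$v+y\le C(1+u),\quad \xi\asymp m^{-\alpha/(1-\alpha)},\quad \gamma\le C/\xi,\quad w'\mathcal R\le C\xi(1+u+yu).\tag{13}$$

**Case $\alpha\le0$.** On $\mathcal O$ we have $\xi\asymp1$. This is clear if $\alpha=0$. If $\alpha<0$, then $\zeta$ is bounded, so $\xi u\ge w-C\ge\theta M$. In that case also $m\ge c>0$. Thus
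$$\mathcal Lw\le C(|\nabla w|^2+M+yu)\quad\text{on }\mathcal O.\tag{14}$$

We absorb $yu$ with the bounded potentials of Lemma 2. We have $\Delta G_1=G_1-u$ and
$$\partial_tG_1=-\mu_1u+(1-\Delta)^{-1}[(\mu_1+f_1)u].$$
The last term is $O(MG_1)=O(M)$. The same holds for $G_2$. Using (12) and $1+(b-1)m=a+\kappa/2\ge a$, we obtain
$$\mathcal LG_1=(au-y)u+O(M),$$
$$-\mathcal LG_2=(mu-bv)v+O(M)\ge(ay-\alpha u)v-CM.$$
If $\alpha<0$, this gives $-\mathcal LG_2\ge cyu-CM$. If $\alpha=0$, then for large $\Lambda$,
$$\mathcal L(G_1-\Lambda G_2)\ge\tfrac12u^2-yu+\tfrac\Lambda2my^2-CM\ge\tfrac14u^2-CM.$$
Indeed, the last inequality is clear when $y\le u/4$. When $y>u/4$, (12) shows that $u\le C$ or $m\ge c$.

In both cases, a fixed linear combination $B$ of $G_1$ and $G_2$ satisfies
$$\mathcal L(w-B)\le C(|\nabla w|^2+M)\quad\text{on }\mathcal O.$$
Since $|B|\le C$ and $|\Delta B|\le CM$, elliptic estimates at scale $M^{-1/2}$ give $|\nabla B|^2\le CM$. At a spatial maximum of $w-B$ in $\mathcal O$ we have $\nabla w=\nabla B$. So, for large $C_1$, the maximum of $w-B-C_1M(t-t_0)$ is attained at time $t_0$ or outside $\mathcal O$. Hence
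$$w\le2\theta M+\max_xw_+(t_0)+C+C_1M(T-t_0).$$
Divide by $M$, let $t_1\to T$, and then let $t_0\to T$. This proves (11).

**Case $0<\alpha<1$.** On $\mathcal O$ we have $\det A\ge c(1+u)^2$ and $\operatorname{tr}A\le C(1+u)$, so $\lambda\asymp1+u$. As $m\to0$, we have $\xi\to\infty$, and $\zeta/\xi\to\delta/\alpha$ by l'Hôpital's rule. Thus $w\le C\xi\lambda$, and $\gamma\le(\Lambda-1)\lambda/w$ for some fixed $\Lambda>1$. By (12),
$$w/\xi=u-y+\zeta/\xi=(1-\alpha)(u-u_*)+o(1)(1+u)\qquad(m\to0).$$

By Lemma 9, choose $\tau$ so that
$$S=v^{-\alpha/(1-\alpha)}\mathbf 1_{\{u\le u_*+\tau\}}\in L^{n+1}(\Omega\times(0,T)).$$
If $u\le u_*+\tau$, then $v\le Cm$, so $\xi\le CS$. If $u>u_*+\tau$, the expansion gives $\xi(1+u)\le Cw$ for small $m$, while $\xi\le C$ for the remaining $m$. By (9) and (13),
$$\mathcal L(w^\Lambda)\le Cw^{\Lambda-1}\big(\lambda(w+M)+S\big)\quad\text{on }\mathcal O.$$

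Let $N=\max_{[t_0,t_1]}w_+$ and $N_0=\max(2\theta M,\max_xw(t_0))$. Take a chart centred at a point where $N$ is attained, and apply (4) to
$$\psi=w_+^\Lambda-N_0^\Lambda-N^\Lambda|x|^2/\rho_0^2.$$
We have $\Gamma\subset\mathcal O$ and $|D\psi|\le CN^\Lambda$ on $\Gamma$. With $g$ the metric, the arithmetic–geometric mean inequality gives, on $\Gamma$,
$$\psi_t\det(-D^2\psi)\le C\lambda^{-n}(\psi_t-\lambda g^{ij}\partial_{ij}\psi)^{n+1}\le C(N+M)^{\Lambda(n+1)}(1+u+S^{n+1}).$$
Consequently
$$N^\Lambda\le N_0^\Lambda+C(N+M)^\Lambda\Big(\int_{t_0}^T\!\!\int_\Omega(1+u+S^{n+1})\Big)^{1/(n+1)}.$$
The last factor tends to zero as $t_0\to T$, and (11) follows.

**Part 2.** If $\delta>0$, then $F(U,1)>0$, so $m(U)\in I=(0,1)$. With $m=\tanh^2s$ we may take
$$w=\max_{s>0}\,(u\tanh s-v\coth s-\delta s).$$
If $\delta=0$, take $w=u-v$ and $m=\xi=1$. Then (9) holds with $\lambda=d_1$ and $\gamma=0$.

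Fix any $\theta>0$. On $\{w>2\theta M\}$ we have $2\theta\le\xi=\sqrt m\le1$, $v\le u$ and $\gamma\le1/\xi$. So (14) holds, and $-\mathcal LG_2=muv+O(M)\ge cyu-CM$. The barrier argument above gives (11) for every $\theta>0$. Letting $s\to\infty$ finishes the proof. ∎

## 7. Boundedness with self-diffusion

We say that $U$ is **aligned** with $\mathbf e=(e_1,e_2)\ge0$, where $e_1+e_2=1$, if
$$\sup_{\overline\Omega\times[0,t_k]}|U-\sigma\mathbf e|=o(M_k).$$

Put $\varepsilon=1/M_k$. For a centre $(x',t')$ with $T/2\le t'\le t_k$ and a radius $r$, the **fast zoom** is
$$V(x,t)=\varepsilon\,U(x'+rx,\,t'+\varepsilon r^2t).$$
We keep the letters $u,v,\sigma$ for the components of $V$ and their sum, so $\sigma\le1$. Then
$$V_t=\Delta\Phi_\varepsilon(V)+r^2(\varepsilon f_1u,\varepsilon f_2v),\qquad -C\le\varepsilon f_i\le C\varepsilon.\tag{15}$$
Here $\Phi_\varepsilon$ and $A_\varepsilon=\Phi_\varepsilon'$ are obtained by replacing $d_i$ with $\varepsilon d_i$.

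**Lemma 10.** *Suppose that $U$ is aligned with $\mathbf e$, and that $c_*=ae_1^2+2e_1e_2+be_2^2>0$. Then every sequence of fast zooms with $r_k\to0$ has a subsequence converging to a constant in $L^2_{\rm loc}$.*

*Proof.* Localizing (7) for (15) bounds $\nabla(au+bv+\sqrt{uv})$ in $L^2_{\rm loc}$. The function $au+bv+\sqrt{uv}$ differs from a fixed positive multiple of $\sigma$ by $o(1)$, uniformly. This controls spatial translations of $\sigma$. The equation bounds $\sigma_t$ in a negative Sobolev space, so $\sigma$ is precompact in $L^2_{\rm loc}$. A limit is a bounded nonnegative ancient weak solution of $\sigma_t=c_*\Delta\sigma^2$, and hence is constant. ∎

Assume $a+b>0$. By §6.1 and symmetry, we may assume $a<1$. If $b\ge1$, Proposition 8 shows that $U$ is aligned with $(0,1)$. If $b<1$, we apply it to both orderings of the species, and $U$ is aligned with $(1,m_*)/(1+m_*)$. In both cases $c_*>0$ and
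$$\det A_0(\mathbf e)=2ae_1^2+4abe_1e_2+2be_2^2>0.$$
So $A_0(\mathbf e)$ has positive eigenvalues.

Consider fast zooms centred at $X_k$. The average $\langle\sigma\rangle_{Q_1}$ tends to $1$ as $r\to0$, and is at most $C\varepsilon r^{-2}$ by Lemma 2. We can therefore choose $r_k\to0$ such that
$$\langle\sigma\rangle_{Q_1}=\tfrac12,\qquad \sigma(0,0)=1.\tag{16}$$
Let $N_k$ be the supremum of $E(V;Q)$ over all parabolic cylinders $Q\subset Q_4$. Lemma 10 allows arbitrary centres and radii, so $N_k\to0$.

Put $E(\rho)=E(V;Q_\rho)$ and $Y=V-\langle V\rangle_{Q_\rho}$, for $\rho\le1$. The sharp maximal function of $Y$ on $Q_\rho$ is at most $CN_k$, and its $L^2$ average is at most $CE(\rho)$. The Fefferman–Stein inequality [FS] therefore gives
$$\langle|Y|^4\rangle_{Q_\rho}^{1/2}\le CN_kE(\rho).\tag{17}$$

Suppose $\langle\sigma\rangle_{Q_\rho}\ge1/4$. For large $k$, alignment places $\mathsf A=A_\varepsilon(\langle V\rangle_{Q_\rho})$ in a fixed compact set of matrices with positive eigenvalues. Rescale $Q_\rho$ to $Q_1$, and write the reaction term as a Laplacian by solving a Dirichlet problem. Since $\Phi_\varepsilon$ is quadratic, (17) gives
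$$Y_t=\Delta(\mathsf AY+J),\qquad \|J\|_{L^2}\le C\big(N_kE(\rho)+r_k^2\rho^2\big).$$

Solve $\pi_t=\mathsf A\Delta\pi+J$ with zero data on the parabolic boundary. Triangularizing $\mathsf A$ and testing successively with the components of $\Delta\pi$ gives $\|\Delta\pi\|_{L^2}\le C\|J\|_{L^2}$. The difference $Y-\Delta\pi$ solves the homogeneous linear system, so it satisfies interior Lipschitz estimates. Hence
$$E(\vartheta\rho)\le C\vartheta E(\rho)+C_\vartheta\big(N_kE(\rho)+r_k^2\rho^2\big)\le\tfrac12E(\rho)+Cr_k^2\rho^2$$
for a fixed small $\vartheta$ and all large $k$.

Iterate this from $\rho=1$. As long as the averages of $\sigma$ stay above $1/4$, their total change is at most
$$C\sum_jE(\vartheta^j)\le C(N_k+r_k^2)=o(1).$$
So the iteration never stops, and $\sigma(0,0)=1/2+o(1)$. This contradicts (16), and proves Theorem 1 when $a+b>0$.

## 8. Boundedness without self-diffusion

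Let $a=b=0$, and by symmetry let $\delta\ge0$. We also use the **slow zoom**
$$V(x,t)=\varepsilon U(x'+rx,\,t'+r^2t),$$
which solves (15) with $\varepsilon V_t$ in place of $V_t$. Put $y=v-u$ and $z=uv$, so that $\sigma^2=y^2+4z$. A slow zoom satisfies
$$y_t=\Delta\phi(y,z)+O(r^2/\varepsilon),\qquad \phi=d_2y-\delta u,\qquad \phi_y=d_2+\delta u/\sigma\in[d_2,d_1],\tag{18}$$
$$\varepsilon z_t-\sigma\Delta z=\varepsilon(d_1v\Delta u+d_2u\Delta v)+O(r^2).\tag{19}$$
A fast zoom satisfies (19) with $z_t$ in place of $\varepsilon z_t$. By Proposition 8, $y\ge-o(1)$ uniformly.

### 8.1. Convex entropies exclude vacuum

**Lemma 11.** *Let $0<L\le1$ and $r_k\to0$. Assume one of the following.*

* *(I) $\delta>0$, the $V_k$ are slow zooms with $r_k^2\le\varepsilon$, and $y\to L$ in measure on $Q_4$.*
* *(II) The $V_k$ are fast zooms, and $2\sqrt z\to L$ in measure on $Q_4$.*

*Then $\sigma\ge L/3$ on $Q_2$ for large $k$.*

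*Proof.* In the two cases define, respectively,
$$\varphi_s=u\tanh s-v\coth s-\varepsilon\delta s\quad(s>0),$$
$$\varphi_s=-u\tan s-v\cot s+\varepsilon\delta s\quad(0<s<\pi/2).$$
Let $w=\max_s\varphi_s$. Uniformly for $\sigma\le1$, we have $w=-y+o(1)$ in case I, and $w=-2\sqrt z+o(1)$ in case II.

For $c\in[-1,0)$, put $\Psi(\tau)=(\tau-c)_+^3$ and
$$h(V)=\int\Psi(\varphi_s(V))\,ds.$$
This function is convex, and it vanishes on the convex set $\{w\le c\}$. Let $\ell=(\ell_1,\ell_2)$ be the gradient of $\varphi_s$ in $V$. Direct calculation gives
$$\ell_1(\ell A_\varepsilon)_2-\ell_2(\ell A_\varepsilon)_1=-\partial_s\varphi_s.$$
Since $\varphi_s\to-\infty$ at both ends of the interval, $\int\Psi''(\varphi_s)\partial_s\varphi_s\,ds=0$. So $h''A_\varepsilon$ is symmetric.

It follows that $h'A_\varepsilon=j'$ for a function $j$ vanishing on $\{w\le c\}$. Integrating $j_v$ from large $v$ gives
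$$j=\int\Psi(\varphi_s)\big(\varepsilon d_2+(1+\ell_1/\ell_2)u\big)\,ds.$$
The factor $1+\ell_1/\ell_2$ is $\cosh^{-2}s$ in case I and $\cos^{-2}s$ in case II.

Put $\mathcal D_h=h''(\nabla V,A_\varepsilon\nabla V)$. By symmetry, the eigenvectors of $A_\varepsilon$ are $h''$-orthogonal. Its eigenvalues lie in $[\varepsilon d_2,C]$. By Cauchy–Schwarz, $(h'Z)^2\le2h\,h''(Z,Z)$. Taking $Z=\partial_iV$ and $Z=A_\varepsilon\partial_iV$ gives
$$\varepsilon|\nabla\sqrt h|^2\le C\mathcal D_h,\qquad |\nabla j|^2\le Ch\,\mathcal D_h.$$
Where $\varphi_s>c$, the quantities $\varphi_s$, $\ell_1u$ and $\ell_2v$ are bounded.

In case I, only $s\le C/\varepsilon$ contributes. Thus $\varepsilon h$ and $j$ are bounded, and the reaction contributes $O(r^2/\varepsilon)$. Since $-\partial_s\varphi_s\le\varepsilon\delta$, we have $\varepsilon h\ge(w-c)_+^4/(4\delta)$. Set $H=\varepsilon h$ and $\Theta=\sqrt H$.

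In case II, $h$ is bounded, and the reaction contributes $O(r^2)$. Since $h_u,h_v\le0$, integration along $V+\tau(1,1)$, $0\le\tau\le2$, gives $j\le Ch$. Since $-\partial_s\varphi_s\le u\cos^{-2}s$, we have $j\ge(w-c)_+^4/4$. Set $H=h$ and $\Theta=j$.

In both cases, uniformly in $k$ and $c$,
$$H_t+C^{-1}|\nabla\Theta|^2\le\Delta j+C\mathbf 1_{\{w>c\}},$$
$$H+|j|\le C\mathbf 1_{\{w>c\}},\qquad \Theta^2\le CH,\qquad \Theta\ge C^{-1}(w-c)_+^4.$$
We now run De Giorgi's iteration. Let $c_i=-L/2-2^{-i}L/4$, and let $b_i$ be the measure of $\{w>c_i\}\cap Q_{2+2^{-i}}$. With $c=c_i$ and a cutoff $\chi$ between consecutive cylinders,
$$\sup_t\int(\chi\Theta)^2+\iint|\nabla(\chi\Theta)|^2\le C4^ib_i.$$
The parabolic Sobolev inequality gives $b_{i+1}\le C^{i+1}b_i^{1+2/n}$. By hypothesis $b_0\to0$ as $k\to\infty$. So for large $k$ we have $b_i\to0$, that is, $w\le-L/2$ on $Q_2$. Finally, $\sigma\ge\max(y,2\sqrt z)$. ∎

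### 8.2. Uniform regularity away from vacuum

Fix $q>n+2$.

**Lemma 12.** *Let $V_k$ be slow zooms with $r_k^2\le\varepsilon$ and $\sigma\ge c>0$ on $Q_1$. Then $\nabla V_k$ is bounded in $L^\infty(Q_{1/2})$, and $D^2V_k$ is bounded in $L^q(Q_{1/2})$.*

*Proof.* The map $(y,z)\mapsto V$ is smooth where $\sigma\ge c$.

Suppose first that $|\nabla V|\le C$ on a cylinder. The coefficients $\sigma$ and $\phi_y$ are then Lipschitz in $x$. The scalar $W^{2,1}_q$ estimate needs no time regularity, so its bound on second derivatives holds for $\varepsilon\partial_t-\sigma\Delta$ uniformly in $\varepsilon$. For concentric subcylinders of radii $\rho<\rho'$, equations (18) and (19) give
$$\|D^2z\|_{L^q(Q_\rho)}\le C\varepsilon\|D^2V\|_{L^q(Q_{\rho'})}+C(\rho'-\rho)^{-2},$$
$$\|D^2y\|_{L^q(Q_\rho)}\le C\|D^2z\|_{L^q(Q_{\rho'})}+C(\rho'-\rho)^{-2}.$$
For small $\varepsilon$, iteration over radii gives an interior $L^q$ bound on $D^2V$. It therefore suffices to bound $\nabla V_k$ on $Q_{3/4}$.

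If this fails, maximize $\rho(X)|\nabla V_k(X)|$, where $\rho(X)$ is the largest radius with $Q_{\rho(X)}(X)\subset Q_1$. Rescale at the maximum point. We obtain slow zooms with $r^2/\varepsilon\to0$ and $|\nabla V(0,0)|=1$. They satisfy $|\nabla V|\le2$ and $\sigma\ge c$ on cylinders whose radii tend to infinity. By the first step, $D^2V$ is bounded in $L^q_{\rm loc}$.

Pass to fast time around any point of a fixed compact set. For each $R$, (19) gives
$$\|z_t-\sigma\Delta z\|_{L^q(Q_R)}\le C_R\,\varepsilon^{1-1/q}.$$
By Krylov–Safonov, $\operatorname{osc}_{Q_1}z\le CR^{-\nu}+o(1)$. As $R$ is arbitrary, this oscillation tends to zero. The $W^{2,1}_q$ estimate then shows that $\nabla z\to0$ at the chosen point. So $\nabla z\to0$ locally uniformly in the slow variables.

By (18), $y$ is locally bounded in $W^{2,1}_q$. Along a subsequence, $y$ and $\nabla y$ converge locally uniformly. The limit is a bounded ancient solution of $y_t=\operatorname{div}(\lambda\nabla y)$ with $\lambda\in[d_2,d_1]$, so it is constant. Hence $\nabla V(0,0)\to0$, a contradiction. ∎

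### 8.3. Averaging the fast variable

**Lemma 13.** *For slow zooms with $r_k^2/\varepsilon\to0$, a subsequence of $y$ converges to a constant in $L^2_{\rm loc}$.*

*Proof.* Put $P=\varepsilon d_1u+z$, so that $\varepsilon u_t=\Delta P+o(1)$. Test the rescaled identity (7) with a spatial cutoff. For every bounded time interval $I$,
$$\limsup_k\int_I\!\int_{B_R}\big(|\nabla\sqrt z|^2+|\nabla P|^2\big)\le C|I|R^{n-2}.\tag{20}$$
We have $\nabla\phi=\phi_y\nabla y+O(|\nabla\sqrt z|)$. So the energy estimate for (18) bounds $\nabla y$ in $L^2_{\rm loc}$. By Aubin–Lions, we may assume $y\to y_\infty$ in $L^2_{\rm loc}$.

*Step 1: fast time increments of $P$ vanish.* Fix $h>0$, and write $[f]=f(t)-f(t-\varepsilon h)$. Then
$$[P]=\big(\varepsilon d_1+v(t)+u(t-\varepsilon h)\big)[u]+u(t-\varepsilon h)[y],$$
and $[y]\to0$ in $L^2_{\rm loc}$. On a fixed cylinder, add to the coefficient of $[u]$ a number $\tau_k$ that tends to zero slowly enough. We can then write
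$$[P]=\omega[u]+J,\qquad \tau_k\le\omega\le C,\qquad \|J\|_{L^2}\le C\tau_k.$$

Solve $\varepsilon\pi_t=\omega\Delta\pi+J$ with zero data on the parabolic boundary. Testing with $\Delta\pi$ gives
$$\iint\omega(\Delta\pi)^2\le\iint J^2/\omega\le C\tau_k.$$
Thus $D=[u]-\Delta\pi$ is bounded in $L^2$, and $\omega D-[P]\to0$ in $L^2$. Moreover $\varepsilon D_t=\Delta(\omega D)+o(1)$. Kato's inequality gives
$$\varepsilon|D|_t\le\Delta|\omega D|+o(1).$$
Hence any weak limit $\mathfrak g$ of $|[P]|$ satisfies $\Delta\mathfrak g\ge0$.

Next put $P^h=h^{-1}\int_0^hP(t-\varepsilon s)\,ds$, so that $[u]=h\Delta P^h+o(1)$. For a cutoff $\chi_R$ at scale $R$, integration by parts and (20) give
$$\int_I\!\int\chi_R[P]^2\le C\int_I\!\int\chi_R[u][P]+o(1)\le Ch|I|R^{n-2}+o(1).$$
So $\int_I\mathfrak g\,dt$ is a nonnegative subharmonic function whose averages over $B_R$ tend to zero. It must vanish. Thus $[P]\to0$ in $L^1_{\rm loc}$ for every $h$.

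*Step 2: $z$ becomes independent of $x$.* By Step 1 and dominated convergence, $P-P^h\to0$ in $L^1_{\rm loc}$. Since $P^h$ is bounded and $|\Delta P^h|\le2/h$ for large $k$, we have $|\nabla P^h|\le Ch^{-1/2}$ locally. Let $h\to\infty$. We obtain $z-c_k(t)\to0$ in $L^1_{\rm loc}$, where $c_k(t)=\langle z(t)\rangle_{B_1}$.

*Step 3: the limit equation.* It follows that $\phi(y,z)-\phi(y_\infty,c_k(t))\to0$ in $L^1_{\rm loc}$. Also,
$$\nabla\phi(y_\infty,c_k(t))=\lambda_k\nabla y_\infty,\qquad \lambda_k\in[d_2,d_1].$$
If $\lambda$ is a weak-$*$ limit of $\lambda_k$, then $\partial_ty_\infty=\operatorname{div}(\lambda\nabla y_\infty)$. So $y_\infty$ is constant. ∎

### 8.4. Conclusion

**Alignment.** We claim that $U$ is aligned with $(\frac12,\frac12)$. If $\delta=0$, this follows from Proposition 8 and symmetry.

Let $\delta>0$, and suppose the claim fails. Since $y\ge-o(1)$, along a subsequence there are centres at which $y\ge2L$, for some $L>0$. By continuity and Lemma 2, there are slow zooms at these centres with
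$$y(0,0)\ge2L,\qquad\langle y\rangle_{Q_1}=L,\qquad r_k^2/\varepsilon\le C.$$
We may assume that $r_k^2/\varepsilon$ converges.

Suppose its limit is positive. The bound on $\int_0^Tuv\,dt$ in Lemma 2 gives $z\to0$ in $L^1_{\rm loc}$. Since $u^2\le z+o(1)$, also $u\to0$ in $L^1_{\rm loc}$. By (2),
$$y_t\le\Delta(d_2y-\delta u)+C(u+\varepsilon).$$
So a weak limit of $y$ is a bounded nonnegative ancient subsolution of the heat equation. By Lemma 2, its averages over $B_R$ are $O(R^{-2})$, uniformly in time. The local maximum principle shows that it vanishes. This contradicts $\langle y\rangle_{Q_1}=L$.

So $r_k^2/\varepsilon\to0$. By Lemma 13, $y\to L$ in $L^2_{\rm loc}$ along a subsequence. By Lemma 11, $\sigma\ge L/3$ on $Q_2$. By Lemma 12 and (18), $y$ is equicontinuous on $Q_{1/2}$. Therefore $y(0,0)\to L$, a contradiction. The claim follows.

**The final contradiction.** Choose fast zooms centred at $X_k$ that satisfy (16). By Lemma 10, along a subsequence $V\to(\frac14,\frac14)$ in $L^2_{\rm loc}$. By Lemma 11, $\sigma\ge1/6$ on $Q_2$.

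For $(x,t)\in Q_1$, the set $B_{\sqrt\varepsilon}(x)\times(t-1,t]$ is the unit cylinder of a slow zoom with radius $r_k\sqrt\varepsilon$. Lemma 12 applies to arbitrary sequences of centres, so its bounds are uniform over these cylinders. Summing over a cover gives
$$\varepsilon\|D^2V\|_{L^q(Q_1)}\le C.$$
By (19), $z_t-\sigma\Delta z$ is bounded in $L^q(Q_1)$. By Krylov–Safonov, $z$ is equicontinuous on $Q_{1/2}$, so $z(0,0)\to1/16$. But alignment and $\sigma(0,0)=1$ give $z(0,0)\to1/4$.

Thus (3) is impossible in every case. The solution is bounded on $[0,T)$, and Corollary 7 bounds its gradient. Theorem 1 follows. ∎
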